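\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\MCG}{\mathit{MCG}}
\newcommand{\PMF}{\mathbf P\mathcal{MF}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathcal C}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\quad}

\begin{document}

\title{Normalizers of surface subgroups and convex cocompactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a subgroup of a word hyperbolic group, isomorphic to the
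fundamental group of a closed, oriented surface $S$ of genus at least $2$,
and let $N$ be its normalizer. We prove that the map from $N/K$ to the mapping
class group of $S$ has finite kernel and convex cocompact image. When $K$ is
normal this is a theorem of Farb and Mosher. The same conclusion holds in a
relatively hyperbolic group if no simple closed curve is parabolic. It follows
that the extension of $\pi_1(S)$ by a group $G$ of mapping classes embeds in a
hyperbolic group if and only if $G$ lies in a convex cocompact subgroup; that
a surface subgroup of a hyperbolic group either is the fiber of a hyperbolic
$3$--manifold subgroup or has undistorted simple closed curves; and that
one-ended hyperbolic subgroups of hyperbolic groups have hyperbolic
normalizers. We show that the last statement is false for free subgroups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Surface subgroups and their normalizers}

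By work of Thurston and Bonahon \cite{Th,Bon}, a closed surface subgroup $K$ of
a cocompact lattice in $\Isom(\mathbf H^3)$ is either quasi-Fuchsian or a
virtual fiber. This determines the normalizer $N$ of $K$. In the first case
$N/K$ is finite, and in the second it is virtually generated by a pseudo-Anosov
mapping class.

The dichotomy breaks down when the lattice is replaced by an arbitrary word
hyperbolic group. There a surface subgroup can be distorted and yet equal to
its own normalizer (see \cite{Ka} and Example~\ref{ExNonsimple}), and it need
not have a Cannon--Thurston map \cite{Du}. We show that the description of the
normalizer nevertheless survives, with convex cocompact groups in the place of
cyclic ones.

Throughout, $S$ is a closed, oriented surface of genus $g\ge2$, and
$\MCG=\Out(\pi_1(S))$ is its extended mapping class group. Following Farb and
Mosher \cite{FM}, a finitely generated subgroup of $\MCG$ is \emph{convex
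cocompact} if its orbits in Teichm\"uller space are quasiconvex. A
\emph{surface subgroup} of a group $\Lambda$ is a subgroup $K$ identified with
$\pi_1(S)$. Its normalizer $N=N_\Lambda(K)$ acts on $K$ by conjugation, which
gives a \emph{monodromy} homomorphism $N/K\to\MCG$.

\begin{theorem}[Normalizers have convex cocompact monodromy]\label{ThmMain}
Let $K$ be a surface subgroup of a word hyperbolic group $\Lambda$, with
normalizer $N$. Then the monodromy $N/K\to\MCG$ has finite kernel and convex
cocompact image. In particular $N$ is finitely generated and word hyperbolic.
\end{theorem}

Nothing is assumed about the way $K$ or $N$ sits in $\Lambda$. We obtain
Theorem~\ref{ThmMain} as a special case of the following result, proved in
Section~\ref{SecProof}. An element of a relatively hyperbolic group is called
\emph{parabolic} if it is conjugate into a peripheral subgroup.

\begin{theorem}[The relatively hyperbolic case]\label{ThmRel}
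Let $\Lambda$ be a finitely generated group, hyperbolic relative to a finite
collection of finitely generated subgroups. Let $K$ be a surface subgroup of
$\Lambda$ in which no essential simple closed curve is parabolic. Then the
conclusions of Theorem~\ref{ThmMain} hold for $K$.
\end{theorem}

The peripheral subgroups are arbitrary, and $K$ may meet them in nonsimple
curves. Some hypothesis on simple curves is needed, since the mapping torus of
a reducible mapping class with a pseudo-Anosov piece has relatively hyperbolic
fundamental group.

\head{Warning} The normalizer need not be quasiconvex, even when $\Lambda$ is
hyperbolic and $N/K$ is infinite (Example~\ref{ExDistorted}). Thus $N$ does
not simply inherit its hyperbolicity from $\Lambda$.

\subsection{Surface group extensions}

For a subgroup $G<\MCG$, let $\Gamma_G$ be its preimage in $\Aut(\pi_1(S))$, so
that there is an exact sequence
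\[
1\to\pi_1(S)\to\Gamma_G\to G\to1 .
\]
Farb and Mosher proved that a word hyperbolic extension of $\pi_1(S)$ has
monodromy with finite kernel and convex cocompact image
\cite[Theorem 1.2]{FM}. This is the case $N=\Lambda$ of Theorem~\ref{ThmMain}.
They proved the converse for free groups. Hamenst\"adt \cite{Ha} proved it in
general, and Mj and Sardar \cite{MS} gave another proof and treated punctured
surfaces. By the converse, every convex cocompact group occurs in
Theorem~\ref{ThmMain}, with $\Lambda=\Gamma_G$. Further characterizations of
convex cocompactness appear in \cite{KL,Ha,DT,BBKL}, and \cite{DDLRS} describes
recent work on hierarchically hyperbolic extensions.

The results on extensions just quoted concern the geometry of $\Gamma_G$
itself. They do not apply when $\Gamma_G$ is only a subgroup of a hyperbolic
group, since such subgroups can fail to be hyperbolic even when they are of
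finite type \cite{IMM}. We can say exactly when this weaker property holds.

\begin{theorem}[Characterizing embeddable extensions]\label{ThmEmbed}
For any subgroup $G<\MCG$, finitely generated or not, the following are
equivalent:
\begin{enumerate}
\item $G$ is contained in a convex cocompact subgroup of $\MCG$.
\item $\Gamma_G$ embeds in a word hyperbolic group.
\item $\Gamma_G$ has a homomorphism to a relatively hyperbolic group which is
injective on $\pi_1(S)$ and takes no essential simple closed curve to a
parabolic element.
\end{enumerate}
Moreover, every embedding of $\Gamma_G$ in a torsion free hyperbolic group
extends to an embedding of $\Gamma_H$, for some convex cocompact $H$ containing
$G$.
\end{theorem}

The proof of Theorem~\ref{ThmRel} also shows that the normalizer accounts for
all distortion of simple closed curves. Fix finite generating sets of $K$ and
$\Lambda$. For a closed curve $c$ on $S$, let $|c|_K$ and $|c|_\Lambda$ be the
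least word lengths in the corresponding conjugacy classes of $K$ and $\Lambda$.

\begin{theorem}[Simple curves are undistorted or $K$ is a fiber]\label{ThmSimple}
Let $K<\Lambda$ be as in Theorem~\ref{ThmMain} or~\ref{ThmRel}, and let $G$ be
the image of the monodromy. There is $C\ge1$ such that every essential simple
closed curve $c$ satisfies
\[
\frac1C\,|c|_\Lambda\ \le\ \min_{\phi\in G}|\phi(c)|_K\ \le\ C\,|c|_\Lambda .
\]
Consequently exactly one of the following holds:
\begin{enumerate}
\item The ratio $|c|_K/|c|_\Lambda$ is bounded over all essential simple closed
curves.
\item $K$ is the fiber subgroup of a subgroup of $\Lambda$ which is the
fundamental group of a closed hyperbolic $3$--manifold fibering over the
circle.
\end{enumerate}
\end{theorem}

So the dichotomy of Thurston and Bonahon holds in every hyperbolic group once
it is restricted to simple curves. Theorems~\ref{ThmEmbed} and~\ref{ThmSimple}
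are proved in Section~\ref{SecConsequences}.

\subsection{An application}

It is natural to ask whether every hyperbolic subgroup of a hyperbolic group
has a hyperbolic normalizer. We settle this in Section~\ref{SecOther}.

\begin{theorem}[Normalizers of hyperbolic subgroups]\label{ThmOther}\hfill
\begin{enumerate}
\item If $K$ is a one-ended word hyperbolic subgroup of a word hyperbolic
group, then the normalizer of $K$ is word hyperbolic.
\item There is a word hyperbolic group with a free subgroup of finite rank
whose normalizer is not finitely generated.
\end{enumerate}
\end{theorem}

\subsection{Some questions}

The group $G$ in Theorem~\ref{ThmSimple} is the stabilizer in $\MCG$ of the
conjugacy class of the inclusion $\pi_1(S)\to\Lambda$. One can consider this
stabilizer for any homomorphism; Andr\'e and Le~Fils \cite{AL} study the case
where it has finite index. In Theorem~\ref{ThmMain}, injectivity cannot be
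weakened to the condition that all essential simple closed curves have images
of infinite order (Example~\ref{ExPants}). We have not been able to answer the
following.

\begin{question}
Let $\rho$ be a homomorphism from $\pi_1(S)$ to a hyperbolic group. If every
infinite order element of the stabilizer of $[\rho]$ is pseudo-Anosov, is that
stabilizer convex cocompact?
\end{question}

Our argument uses local finiteness, so it also leaves open:

\begin{question}
Does Theorem~\ref{ThmMain} hold when $\Lambda$ is a mapping class group and $K$
is purely pseudo-Anosov?
\end{question}

\subsection{Sketches of proofs}

The proof in \cite{FM} starts from a Cayley graph of the quotient group and
establishes flaring over its geodesics. Here $N/K$ is not known in advance to
be finitely generated, so we work in the other direction and map the curve
graph of $S$ to $N/K$.

Two disjoint curves are edges of a triangulation of $S$ with $4g$ triangles.
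Straightening this triangulation in $\Lambda$ gives a coarse pleated surface,
whose diameter modulo $K$ is bounded independently of the curves. At a point of
such a surface, $K$ is generated by short elements. There are only finitely
many sets of short elements, so these points lie in finitely many $N$--orbits.
A path in the curve graph thus yields a path of comparable length in $N/K$.
This proves finite generation and convex cocompactness at the same time.

The ingredients have well known ancestors. The pigeonhole argument with pleated
surfaces is Thurston's \cite{Th}, and Minsky \cite{Mi} used pleated surfaces to
build Lipschitz projections of the curve complex. Bounded diameter estimates
for surfaces in Gromov hyperbolic spaces are due to Barnard \cite{Ba1,Ba2}.
Related arguments underlie the finiteness theorems for conjugacy classes of
subgroups of Delzant \cite{De}, Dahmani \cite{Da2} and Bowditch \cite{Bo2}.
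Proposition~\ref{PropDiam} is an estimate of this kind, which we prove from
scratch in the form we need. To our knowledge the consequences for normalizers
are new.

\section{Background}

\subsection{Coarse language}

Let $X$ be a connected hyperbolic graph with edges of length $1$, and write
$(a|b)_y=\frac12\bigl(d(y,a)+d(y,b)-d(a,b)\bigr)$. For a large enough integer
$\delta\ge1$ the following hold \cite[III.H.1]{BH}.
\begin{itemize}
\item[(H1)] $(a|b)_y\ge\min\{(a|w)_y,(w|b)_y\}-\delta$.
\item[(H2)] Points of geodesics $[a,b]$ and $[a,w]$ at the same distance
$s\le(b|w)_a$ from $a$ are within $\delta$ of each other.
\item[(H3)] $(a|b)_y\le d(y,[a,b])\le(a|b)_y+\delta$.
\item[(H4)] A $9\delta$--local geodesic lies in the $2\delta$--neighborhood of
any geodesic joining its endpoints.
\end{itemize}
We also use the standard chain inequality behind visual metrics.

\begin{lemma}\label{LemChain}
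Fix $y\in X$ and put $u(a,b)=2^{-(a|b)_y/(2\delta)}$. For any points
$z_0,\dots,z_n$ with $n\ge1$ we have
$u(z_0,z_n)\le2\sum_{i=1}^n u(z_{i-1},z_i)$.
\end{lemma}

\begin{proof}
By (H1), $u(a,b)\le\sqrt2\max\{u(a,w),u(w,b)\}$. Let $\sigma$ be the sum, and
let $q$ be the first index at which the partial sum exceeds $\sigma/2$. By
induction on $n$ we have $u(z_0,z_{q-1})\le\sigma$ if $q>1$, and
$u(z_q,z_n)\le\sigma$ if $q<n$. Also $u(z_{q-1},z_q)\le\sigma$. Now apply the
first inequality at most twice.
\end{proof}

\subsection{Cusped spaces}\label{SecCusped}

Let $\Lambda$ be as in Theorem~\ref{ThmRel}. Its \emph{cusped space} $X$ is
obtained from a Cayley graph $X_0$ by attaching a combinatorial horoball to
each coset of each peripheral subgroup \cite[Section 3]{GM}. We identify
$\Lambda$ with the vertex set of $X_0$. Only these properties are needed:
\begin{itemize}
\item[(C1)] $X$ is a connected, locally finite, hyperbolic graph, and $\Lambda$
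acts on it by automorphisms, freely on vertices.
\item[(C2)] For each $h$, the vertices within $h$ of $X_0$ form finitely many
$\Lambda$--orbits.
\item[(C3)] The stabilizer of each component of $X-X_0$ is conjugate to a
peripheral subgroup.
\end{itemize}
For Theorem~\ref{ThmMain} there are no peripheral subgroups and $X=X_0$.

\subsection{The curve graph and convex cocompactness}

From now on a \emph{curve} is an isotopy class of essential simple closed
curves on $S$. The \emph{curve graph} $\C$ has the curves as vertices, two
distinct curves being adjacent if they can be realized disjointly. It is
connected and has more than one vertex. We quote three results.

\begin{theorem}[\cite{KL,Ha}]\label{ThmKLH}
A finitely generated subgroup $G<\MCG$ is convex cocompact if and only if an
orbit map $G\to\C$ is a quasi-isometric embedding.
\end{theorem}

\begin{theorem}[\cite{Ha,MS}]\label{ThmHam}
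If $G<\MCG$ is convex cocompact then $\Gamma_G$ is word hyperbolic.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1, Proposition 3.1]{FM}}]\label{ThmFM}
A convex cocompact subgroup of $\MCG$ is word hyperbolic, and its infinite
order elements are pseudo-Anosov.
\end{theorem}

\section{Pleated triangulations}\label{SecPleated}

Let $K<\Lambda$ be as in Theorem~\ref{ThmRel}, and let $X$ be the cusped space.
A vertex $x$ of $X$ is \emph{minimal} for $k\in K$ if it minimizes $d(x,kx)$
among vertices. It is minimal for a curve $c$ if it is minimal for some element
of $K$ representing $c$.

\begin{proposition}[Bounded diameter]\label{PropDiam}
There is a constant $R$, depending only on $g$ and the action of $\Lambda$ on
$X$, with the following property. Let $k,k'\in K$ represent adjacent curves
$c,c'$, and let $x,x'$ be minimal for $k,k'$. Then there is a connected,
$K$--invariant subgraph $W\subset X$ such that:
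\begin{enumerate}
\item $W$ contains $x'$ and a geodesic from $x$ to $kx$;
\item $W$ contains a vertex of $X_0$;
\item $d(w,Kw')\le R$ for all vertices $w,w'$ of $W$.
\end{enumerate}
\end{proposition}

\subsection{Straightening a triangulation}

Realize $c,c'$ disjointly and pick a point on each. By triangulating the pieces
of $S$ cut along $c\cup c'$, we get a triangulation of $S$ whose only vertices
are these two points and in which $c,c'$ are edges. Triangles may have
identifications on their boundaries. By Euler characteristic there are $4g$ of
them. No edge is a null-homotopic loop. Indeed, such a loop would bound a
triangulated disc, which must have an interior vertex and would therefore
contain $c$ or $c'$.

Lift to a triangulation $\tau$ of the plane $\widetilde S$. Its triangles are
embedded. The lifts of $c$ and $c'$ are properly embedded edge paths, which we
call \emph{lines}. Every vertex of $\tau$ lies on a line.

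Choose vertices $v,v'$ on the lines preserved by $k,k'$. Define a
$K$--equivariant map $f$ from the $1$--skeleton $\tau^1$ to $X$ by setting
$f(v)=x$ and $f(v')=x'$, and sending each edge to a geodesic (possibly a
point). Put $W=f(\tau^1)$. We measure lengths along edges of $\tau$ in $X$, and
write $(a|b)_y$ for $(f(a)|f(b))_y$. A \emph{node} of an edge is a point of it
that maps to a vertex of $X$.

\begin{lemma}\label{LemLine}
If the edges of a line have length $\ell\ge10\delta$, then $f$ maps the line to
a $9\delta$--local geodesic.
\end{lemma}

\begin{proof}
By symmetry and equivariance it suffices to consider the line preserved by $k$,
for which $\ell=d(x,kx)$. For any vertex $z$ on its image, the subpath from $z$
to $kz$ has length $\ell\le d(z,kz)$, so it is a geodesic. Every subpath of
length at most $\ell-1$ lies in one of these.
\end{proof}

Let $\Delta$ be a triangle of $\tau$ with vertices $a,b,w$. The \emph{internal
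point} of the side $ab$ is the point at distance $(b|w)_a$ from $a$. It divides
the side into two \emph{half-sides}. By (H2), the images of the three internal
points are within $\delta$ of one another. Choose one of these images,
equivariantly, and call it the \emph{center} $m(\Delta)$.

For each integer $s$ with $0<s<(b|w)_a$, join the nodes of $ab$ and $aw$ at
distance $s$ from $a$ by an arc in $\Delta$, called a \emph{rung}. Do this at
every corner of every triangle, keeping the rungs disjoint and
$K$--invariant. Let $\Omega\subset\widetilde S$ be the union of $\tau^1$ and the
rungs. By (H2), $f$ extends equivariantly to $\Omega$ so that each rung maps to
a geodesic of length at most $\delta$.

The hypothesis on parabolics is used only in the next lemma.

\begin{lemma}\label{LemDeep}
Each component $Z$ of $f^{-1}(X-X_0)\subset\Omega$ has trivial stabilizer in
$K$.
\end{lemma}

\begin{proof}
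The stabilizer $K_Z$ preserves a component of $X-X_0$, so it consists of
parabolic elements by (C3). The quotient $Z/K_Z$ is a connected open subset of
the finite graph $\Omega/K$, which is embedded in $S$. The image of
$\pi_1(Z/K_Z)$ in $K$ is $K_Z$, up to conjugacy. The fundamental group of a
graph is generated by conjugates of embedded circles. So if $K_Z\ne1$, some
embedded circle in $Z/K_Z$ is essential in $S$. This is a parabolic simple
closed curve, contrary to hypothesis.
\end{proof}

\subsection{The diameter bound}

By (C1) and (C2) there is $M\ge1$ such that, for each vertex $y$ with
$d(y,X_0)\le7\delta$, at most $M$ elements of $\Lambda$ move $y$ by $6\delta$ or
less. Choose an integer $R_0\ge14\delta$ so large that
\begin{equation}\label{EqR}
240\,g\,\delta M\sum_{j\ge R_0}2^{-(j-7\delta)/(2\delta)}\le\frac1{16}.
\end{equation}

\begin{lemma}\label{LemCenter}
Every vertex $y$ of $W$ is within $R_0$ of the center of some triangle of
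$\tau$.
\end{lemma}

The idea replaces the area bound for a hyperbolic surface. If all centers were
far from $y$, the triangles passing near $y$ would be very thin there, and the
sum of their widths would be small. One could then walk across them forever
without leaving the vicinity of $y$.

\begin{proof}
Put $r(\Delta)=d(y,m(\Delta))$, and suppose that $r(\Delta)\ge R_0$ for all
$\Delta$. Call an edge of $\tau$ \emph{near} if its image passes within
$3\delta$ of $y$. On each near edge choose a node $p$ with
$d(y,f(p))\le3\delta$.

\head{Step 1: crossing one triangle.} Let $E$ be a near side of $\Delta$ with
chosen node $p$, and let $t$ be the distance from $p$ to the internal point of
$E$. Then
\begin{equation}\label{EqT}
|t-r(\Delta)|\le4\delta .
\end{equation}
Hence $t\ge10\delta$. In particular $E$ has length at least $10\delta$, and $p$
lies in exactly one half-side. Label the vertices of $\Delta$ so that $E=ab$ and
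$p$ is in the half-side at $a$, at distance $s$ from $a$. Let $w$ be the third
vertex, so that $s+t=(b|w)_a$. Passing from $a$ to $p$ lowers the distances to
$b$ and $w$ by at most $s$ each, so $(b|w)_{f(p)}\ge t$. Therefore
\begin{equation}\label{EqJump}
(b|w)_y\ge t-3\delta\ge r(\Delta)-7\delta .
\end{equation}
Call $aw$ the \emph{exit edge}. Either $p=a$, or a rung joins $p$ to the exit
edge.

\head{Step 2: walking across triangles.} Let $E_0$ be an edge whose image
contains $y$, and let $\Delta_1$ be a triangle containing $E_0$. If $E_{i-1}$ is
a near side of $\Delta_i$, with chosen node $p_{i-1}$, let $E_i$ be the exit
edge and let $\Delta_{i+1}$ be the other triangle containing $E_i$. This traces
a path without backtracking in the dual graph of $\tau$. Let $a_i$ and $b_i$ be
the endpoints of $E_i$ to the left and to the right of this path. From $E_{i-1}$
to $E_i$, one of the two endpoints stays fixed. The other is replaced by a
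vertex whose Gromov product with it at $y$ is at least $r(\Delta_i)-7\delta$, by
\eqref{EqJump}.

\begin{claim}
Suppose that $E_0,\dots,E_{n-1}$ are near and $\Delta_1,\dots,\Delta_n$ are
distinct. Then for $0\le i,i'\le n$,
\begin{equation}\label{EqCluster}
(a_i|a_{i'})_y\ge6\delta\ \text{ if }a_i\ne a_{i'},\qquad
(b_i|b_{i'})_y\ge6\delta\ \text{ if }b_i\ne b_{i'},
\end{equation}
and $E_n$ is near.
\end{claim}

To prove this, consider the triples $(\Delta_i,E_{i-1},p_{i-1})$ for
$1\le i\le n$. We first show that each $K$--orbit contains at most $M$ of them.
Suppose that $h\in K$ carries one triple to another. Then $d(y,hy)\le6\delta$.
If $d(y,X_0)\le7\delta$, there are at most $M$ such elements $h$, as required.

Suppose instead that $d(y,X_0)>7\delta$. For $1\le i<n$, join $p_{i-1}$ to $p_i$
in $\Omega$ by following the rung to $E_i$ (if one is needed) and then moving
along $E_i$. The image of the rung stays within $4\delta$ of $y$. The rest maps
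to a geodesic with endpoints within $4\delta$ and $3\delta$ of $y$, so it stays
within $7\delta$ of $y$. Thus $p_0,\dots,p_{n-1}$ lie in one component of
$f^{-1}(X-X_0)$. The element $h$ preserves this component, so $h=1$ by
Lemma~\ref{LemDeep}, and the orbit contains only one of the triples.

Now fix an integer $j$ and consider those $i$ with $j\le r(\Delta_i)<j+1$. By
\eqref{EqT}, the distance from $p_{i-1}$ to the internal point lies in a fixed
interval of length $8\delta+1$. A half-side has at most $8\delta+2\le10\delta$
such nodes. There are $4g$ orbits of triangles, each with six half-sides. So the
triples in question fall into at most $240g\delta$ orbits, and there are at most
$240g\delta M$ such indices $i$. By \eqref{EqR},
\[
\sum_{i=1}^n2^{-(r(\Delta_i)-7\delta)/(2\delta)}\le\frac1{16}.
\]
Apply Lemma~\ref{LemChain} to the sequence from $a_i$ to $a_{i'}$, with
consecutive repetitions deleted. If $a_i\ne a_{i'}$ we get
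$2^{-(a_i|a_{i'})_y/(2\delta)}\le1/8$. The same holds for the $b_i$, which
proves \eqref{EqCluster}.

Finally $(a_0|b_0)_y=0$, because $y\in f(E_0)$. Apply (H1) at most twice to the
sequence $a_0,a_n,b_n,b_0$, omitting $a_n$ if it equals $a_0$ and $b_n$ if it
equals $b_0$. Together with \eqref{EqCluster} this gives
\[
0\ge\min\{6\delta,(a_n|b_n)_y\}-2\delta .
\]
So $(a_n|b_n)_y\le2\delta$, and $E_n$ is near by (H3). The claim is proved.

\head{Step 3: the walk cannot close up.} Only finitely many edges are near,
since there are finitely many $K$--orbits of edges, $X$ is locally finite, and
$K$ acts freely on its vertices. By the claim, the walk therefore continues
until a first repetition $\Delta_{n+1}=\Delta_j$ with $j\le n$. At that stage
$E_0,\dots,E_n$ are near and \eqref{EqCluster} holds.

The triangles $\Delta_j,\dots,\Delta_n$ form an embedded cycle in the dual
graph. This is a simple closed curve $\gamma$ in the plane that crosses each of
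$E_j,\dots,E_n$ once and crosses no other edge. The vertices $a_j,\dots,a_n$ lie
on one side of $\gamma$ and $b_j,\dots,b_n$ on the other. Say the former lie
inside.

The line through $a_n$ is properly embedded, so it crosses $\gamma$ in both
directions from $a_n$. Let $E_i$ and $E_{i'}$ be the first crossing edges in the
two directions. Their outer endpoints $b_i,b_{i'}$ are distinct, and the segment
of the line between them contains the near edge $E_i$. That edge has length at
least $10\delta$ by Step~1. By Lemma~\ref{LemLine} and (H4), a geodesic from
$f(b_i)$ to $f(b_{i'})$ passes within $5\delta$ of $y$. So
$(b_i|b_{i'})_y\le5\delta$ by (H3), contradicting \eqref{EqCluster}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropDiam}]
The graph $W$ is connected and $K$--invariant, and (1) holds by construction. If
$W$ missed $X_0$, then $\tau^1$ would lie in a single component of
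$f^{-1}(X-X_0)$. That component would be preserved by $K$, contradicting
Lemma~\ref{LemDeep}. This proves (2). The image of $W$ in $K\backslash X$ is a
connected graph, and by Lemma~\ref{LemCenter} its vertices are covered by $4g$
balls of radius $R_0$. So (3) holds with $R=4g(2R_0+1)$.
\end{proof}

\section{Hyperbolic overgroup implies convex cocompact monodromy}\label{SecProof}

We keep the notation of Section~\ref{SecPleated}, and let $G<\MCG$ be the image
of $N/K$.

\subsection{Short generating sets}

For $\lambda\in\Lambda$ put
\[
A_\lambda=\{h\in K : d(\lambda,h\lambda)\le2R+1\},
\]
a finite set, and let $Y=\{\lambda\in\Lambda : A_\lambda\text{ generates }K\}$.

\begin{lemma}\label{LemShort}
Let $W$ be as in Proposition~\ref{PropDiam}, and let $\lambda\in W\cap\Lambda$.
Suppose that $w$ is a vertex of $W$ with $d(w,\lambda)\le R$, that $h\in K$, and
that $W$ contains an edge path of length $\ell\ge1$ from $w$ to $hw$. Then $h$
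is a product of $\ell$ elements of $A_\lambda$. In particular $\lambda\in Y$.
\end{lemma}

\begin{proof}
Let $w_0,\dots,w_\ell$ be the vertices of the path. By
Proposition~\ref{PropDiam}(3), choose $h_i\in K$ with $d(w_i,h_i\lambda)\le R$,
taking $h_0=1$ and $h_\ell=h$. Then $h_{i-1}^{-1}h_i\in A_\lambda$ for each $i$.
For the last statement take $w=\lambda$ and use that $W$ is connected and
$K$--invariant.
\end{proof}

\begin{lemma}\label{LemFinite}
The set $Y$ is a finite union of orbits $N\lambda_1,\dots,N\lambda_q$.
\end{lemma}

\begin{proof}
For $n\in N$ we have $A_{n\lambda}=nA_\lambda n^{-1}$, so $Y$ is
$N$--invariant. If $\lambda\in Y$, then $\lambda^{-1}K\lambda$ is generated by
a subset of the finite set $\{s\in\Lambda : d(1,s)\le2R+1\}$. So there are only
finitely many possibilities for $\lambda^{-1}K\lambda$. If
$\lambda^{-1}K\lambda=\mu^{-1}K\mu$, then $\mu\lambda^{-1}\in N$.
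\end{proof}

\subsection{Proof of Theorems~\ref{ThmMain} and~\ref{ThmRel}}

Fix a curve $c_0$ and a minimal vertex $x_0$ for it. Put
\[
R'=R+d(1,x_0)+\max_j d(1,\lambda_j).
\]
Every curve is adjacent to some other curve. So by Proposition~\ref{PropDiam}
and Lemma~\ref{LemShort}, every minimal vertex of every curve is within $R$ of
$Y$. By Lemma~\ref{LemFinite} it is within $R'$ of $N$. Let
\[
\Sigma=\{s\in N : d(1,s)\le2R'+R\},
\]
a finite set.

Let $n\in N$ have monodromy $\phi$. Choose an edge path
$c_0,c_1,\dots,c_m=\phi(c_0)$ in $\C$ with
\[
1\le m\le d_\C(c_0,\phi(c_0))+2 .
\]
The vertex $x_m=nx_0$ is minimal for $c_m$. For $0<i<m$ choose any minimal
vertex $x_i$ for $c_i$. Choose $n_i\in N$ with $d(x_i,n_i)\le R'$, taking
$n_0=1$ and $n_m=n$.

Proposition~\ref{PropDiam}, applied to $c_{i-1}$ and $c_i$, gives $h_i\in K$
with $d(x_{i-1},h_ix_i)\le R$. Hence $d(n_{i-1},h_in_i)\le2R'+R$, that is,
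$n_{i-1}^{-1}h_in_i\in\Sigma$. The product of these $m$ elements is congruent to
$n$ modulo $K$. Therefore the image of $\Sigma$ generates $N/K$, and in the
resulting word metric
\begin{equation}\label{EqMain}
|nK|\le d_\C(c_0,\phi(c_0))+2 .
\end{equation}

By \eqref{EqMain}, the kernel of the monodromy lies in the ball of radius $2$,
so it is finite. The group $G$ is finitely generated, so its orbit map to $\C$
is Lipschitz. By \eqref{EqMain} that map is a quasi-isometric embedding. Thus
$G$ is convex cocompact, by Theorem~\ref{ThmKLH}.

Conjugation on $K$ maps $N$ onto $\Gamma_G$, with kernel the centralizer of
$K$. Since $K$ has trivial center, this centralizer injects into the kernel of
the monodromy, and so is finite. By Theorem~\ref{ThmHam}, $N$ is word
hyperbolic. \qed

\subsection{Proofs of Theorems~\ref{ThmEmbed} and~\ref{ThmSimple}}
\label{SecConsequences}

\begin{proof}[Proof of Theorem~\ref{ThmEmbed}]
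If $G<H$ with $H$ convex cocompact, then $\Gamma_G<\Gamma_H$, and $\Gamma_H$ is
hyperbolic by Theorem~\ref{ThmHam}. So (1) implies (2), and (2) trivially
implies (3). Assume (3), and let $K$ be the image of $\pi_1(S)$. The image of
$\Gamma_G$ normalizes $K$ and has monodromy $G$. So $G$ lies in the monodromy
group $H$ of the full normalizer $N$, which is convex cocompact by
Theorem~\ref{ThmRel}. If the target is torsion free, the surjection
$N\to\Gamma_H$ has trivial kernel, and its inverse extends the given embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmSimple}]
We may use the generating set of $\Lambda$ that defines $X_0$. For $\phi\in G$,
the curves $c$ and $\phi(c)$ are conjugate in $\Lambda$. So
$|c|_\Lambda=|\phi(c)|_\Lambda\le C|\phi(c)|_K$, where $C$ bounds the lengths in
$\Lambda$ of the generators of $K$.

For the other inequality, let $k$ represent $c$, let $x$ be minimal for $k$, and
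put $\ell=d(x,kx)$. Then $1\le\ell\le|c|_\Lambda$. Take $W$ from
Proposition~\ref{PropDiam}, using any adjacent curve $c'$. By parts (2) and (3)
there is $\lambda\in W\cap\Lambda$ with $d(x,\lambda)\le R$. By
Lemma~\ref{LemShort}, $k$ is a product of $\ell$ elements of $A_\lambda$, and
$\lambda=n\lambda_j$ for some $n\in N$ and some $j$. So $n^{-1}kn$ is a product
of $\ell$ elements of the fixed finite set
$A_{\lambda_1}\cup\dots\cup A_{\lambda_q}$. It represents $\phi^{-1}(c)$, where
$\phi\in G$ is the monodromy of $n$. After enlarging $C$ we get
$|\phi^{-1}(c)|_K\le C|c|_\Lambda$.

If $G$ is finite, this inequality gives (1). In that case $N/K$ is finite, so
(2) fails. If $G$ is infinite, then by Theorem~\ref{ThmFM} it contains an
orientation preserving pseudo-Anosov class $\phi$. The subgroup generated by $K$
and a lift of $\phi$ is the fundamental group of the mapping torus of $\phi$,
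which is hyperbolic by Thurston's theorem. So (2) holds. Here (1) fails, because
$|\phi^i(c)|_\Lambda$ is constant while $|\phi^i(c)|_K\to\infty$.
\end{proof}

\section{Extending the theory to other subgroups}\label{SecOther}

\subsection{One-ended subgroups}

We use the following consequence of JSJ theory.

\begin{fact}\label{FactJSJ}
Let $K$ be a one-ended hyperbolic group that is not virtually a closed surface
group. If $\Out(K)$ is infinite, then $K$ has a two-ended subgroup whose
conjugacy class has finite orbit under $\Aut(K)$.
\end{fact}

Indeed, $K$ then splits over a two-ended subgroup \cite{Pa,BF}, and one may take
any edge group of Bowditch's canonical splitting \cite{Bo1}.

\begin{proof}[Proof of Theorem~\ref{ThmOther}(1)]
Let $\Lambda$ be the ambient group and $N$ the normalizer of $K$. Suppose first
that $K$ is not virtually a surface group. We show that $N/K$ is finite. The
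centralizer of $K$ in $\Lambda$ is finite because $K$ is nonelementary, which
settles the case where $\Out(K)$ is finite. Otherwise take $E<K$ as in
Fact~\ref{FactJSJ}. Then $K\cdot(N\cap N_\Lambda(E))$ has finite index in $N$. A
two-ended subgroup of a hyperbolic group has finite index in its normalizer, so
again $N/K$ is finite. In both cases $N$ is hyperbolic.

Now suppose that $K$ is virtually a surface group. Choose a characteristic
finite index subgroup $K_0<K$ which is a closed orientable surface group, and
put $Q=N_\Lambda(K_0)/K_0$. By Theorems~\ref{ThmMain}, \ref{ThmKLH}
and~\ref{ThmFM}, $Q$ is hyperbolic and its orbit map to the curve graph is a
quasi-isometric embedding. We have $N<N_\Lambda(K_0)$, and $N/K_0$ is the
normalizer in $Q$ of the finite subgroup $K/K_0$. It contains the centralizer of
$K/K_0$ with finite index, and so it is quasiconvex in $Q$
\cite[III.$\Gamma$.3--4]{BH}. By Theorem~\ref{ThmKLH}, its image $H$ in the
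mapping class group is convex cocompact. Since $N$ maps onto $\Gamma_H$ with
finite kernel, it is hyperbolic by Theorem~\ref{ThmHam}.
\end{proof}

\subsection{Free subgroups}

The remaining constructions rest on one combination theorem.

\begin{fact}\label{FactComb}
Let $E$ be a malnormal, quasiconvex subgroup of a torsion free hyperbolic group
$B$. For any embedding of $E$ in a hyperbolic group $H$, the amalgam $B*_EH$ is
hyperbolic.
\end{fact}

Here $E$ may be distorted in $H$. The group $B$ is hyperbolic relative to $E$
\cite[Theorem 7.11]{Bo3}, so the amalgam is hyperbolic relative to $H$
\cite[Theorem 0.1(2)]{Da1}, and hence hyperbolic \cite[Corollary 2.41]{Os}.

\begin{proof}[Proof of Theorem~\ref{ThmOther}(2)]
By \cite{BFH} there is a hyperbolic group $B=A\rtimes F$ with $A$ a nonabelian
free group of finite rank and $F$ free of rank $2$. Passing to finite index
subgroups of $F$ gives hyperbolic groups $A\rtimes E$ with $E$ free of any
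finite rank at least $2$. In such a group $E$ is a retract, hence quasiconvex.
It is also malnormal. For if $a\in A$ conjugates $e\in E-\{1\}$ into $E$, then
projecting to $E$ shows that $a$ commutes with $e$. As there is no $\Z^2$
subgroup, $a=1$.

Choose nontrivial $a\in A$ and $t\in F$. For large $m$ the subgroup
$E_2=\langle a^m,t^m\rangle$ of $B$ is free of rank $2$. Put $E_1=A$. Then
$E_1\cap E_2$ is the normal closure of $a^m$ in $E_2$, which is not finitely
generated.

For $i=1,2$, take a hyperbolic group $B_i=A_i\rtimes E_i$ as above, with $A_i$ a
new copy of $A$. By two applications of Fact~\ref{FactComb},
\[
\Lambda=B_1*_{E_1}B*_{E_2}B_2
\]
is hyperbolic. Let $\pi\colon\Lambda\to B$ be the retraction that kills $A_1$
and $A_2$. By Bass--Serre theory, $\ker\pi$ is the free product of the groups
$bA_ib^{-1}$, for $i=1,2$ and $bE_i\in B/E_i$. In particular
$K=\langle A_1,A_2\rangle=A_1*A_2$ is free of finite rank.

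Let $N$ be the normalizer of $K$. It contains $E_1\cap E_2$. Conversely, let
$n\in N$ and put $b=\pi(n)$. Then $K$ and $bKb^{-1}$ are conjugate in $\ker\pi$,
so they have the same image in its abelianization. That abelianization is a
direct sum of nonzero groups indexed by $B/E_1\sqcup B/E_2$. The two images are
the sums of the terms indexed by $E_1,E_2$ and by $bE_1,bE_2$ respectively. Hence
$b\in E_1\cap E_2$. So $\pi(N)=E_1\cap E_2$, and $N$ is not finitely generated.
\end{proof}

\subsection{Three examples}

We end with the examples promised in the introduction.

\begin{example}[A normalizer that is not quasiconvex]\label{ExDistorted}
By \cite[Theorem 1.4]{FM} there is a free, convex cocompact group
$F=\langle\phi,\psi\rangle$ of rank $2$ with $\phi$ in the Torelli group. Put
$\Lambda=\Gamma_F$. The mapping torus of $\phi$ has first Betti number greater
than $1$, so it has a second fibration \cite{Th2}, with fiber subgroup
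$K\ne\pi_1(S)$. The normalizer $N$ of $K$ in $\Lambda$ contains the infinite
normal subgroup $\pi_1(S)$, so if it were quasiconvex it would have finite
index. But the image of $N$ in $F$ normalizes the image of $K$, a nontrivial
subgroup of $\langle\phi\rangle$. The image of $N$ is therefore cyclic, and $N$
has infinite index.
\end{example}

\begin{example}[Theorem~\ref{ThmSimple} fails for nonsimple curves]
\label{ExNonsimple}
This is a construction of I.~Kapovich \cite{Ka}. Take $B=A\rtimes F$ as above,
and identify $A$ with a malnormal subgroup of $K=\pi_1(S)$. The group
$\Lambda=K*_AB$ is hyperbolic by Fact~\ref{FactComb}. Since $K$ fixes exactly
one vertex of the Bass--Serre tree, it is its own normalizer. For nontrivial
$a\in A$ and $t\in F$, the elements $t^iat^{-i}$ are all conjugate in $\Lambda$.
They are pairwise nonconjugate in $A$, because $B$ contains no $\Z^2$, and hence
in $K$, by malnormality. So their lengths $|\cdot|_K$ are unbounded.
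\end{example}

\begin{example}[Injectivity on simple curves is not enough]\label{ExPants}
Let $S$ be a pair of pants $P$ with a one-holed torus $S_i$ attached to each
boundary curve $\alpha_i$, oriented so that $\alpha_1\alpha_2\alpha_3=1$ in
$\pi_1(P)$. Put $(n_1,n_2,n_3)=(2,3,-5)$. Form $\Lambda$ by amalgamating the
three groups $\pi_1(S_i)$ to an infinite cyclic group $\langle z\rangle$ along
$\alpha_i=z^{n_i}$. It is hyperbolic by Fact~\ref{FactComb}, and there is an
evident homomorphism $\rho\colon\pi_1(S)\to\Lambda$.

Every curve has image of infinite order. This is clear for a curve in one of the
$S_i$. Put any other curve in minimal position with respect to the $\alpha_i$.
Its arcs in $S_i$ are essential. An arc in $P$ from $\alpha_i$ to itself
represents a double coset
$\langle\alpha_i\rangle\alpha_j^{\pm1}\langle\alpha_i\rangle$ with $j\ne i$,
whose image misses $\langle z^{n_i}\rangle$ because $n_i$ does not divide $n_j$.
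So the curve maps to a cyclically reduced loop in the graph of groups, which has
infinite order.

Now consider the automorphism that fixes $\pi_1(P)$ and conjugates each
$\pi_1(S_i)$ by $\alpha_i^{30/n_i}$. It is a nontrivial multitwist, and it
changes $\rho$ by conjugation by $z^{30}$. By Theorem~\ref{ThmFM}, the
stabilizer of $[\rho]$ is not convex cocompact.
\end{example}

\end{document}
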